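\documentclass[11pt,leqno,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title[A uniform bound for the dimension of caloric measure]{A Bernis type inequality and a uniform bound for the dimension of caloric measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
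This paper concerns the size of the set through which Brownian motion leaves a region of space-time. Badger and Genschaw proved that caloric measure in $\R^n\times\R$ has parabolic Hausdorff dimension at most $n+2-\beta_n$, for some non-explicit $\beta_n>0$ depending on $n$. We prove that $\beta_n\ge 1/50$ for every $n\ge1$, with no assumption on the domain. This strengthens the recent theorem that the dimension gap for harmonic measure is bounded below independently of $n$. The proof adapts the method by which Alazard and Bresch found strong Lyapunov functionals for free surface flows. We extend the Green function to one more variable and compute the dissipation rates of several entropies with respect to that variable. A Bernis type inequality, whose constants do not involve the dimension, then prevents the dissipation from concentrating on small sets.
\end{abstract}

\maketitle

\section{Introduction}

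\subsection*{The problem}
Let $n\ge1$. We write $X=(x,s)$ for a point of $\R^{n+1}=\R^n\times\R$, and we use the distance $\|X-Y\|$, where
\[
\|X\|=\max\{|x|,|s|^{1/2}\}.
\]
Open balls $B(X,\rho)$ and Hausdorff dimensions always refer to this distance. Thus $\R^{n+1}$ has dimension $n+2$. The symbols $\nabla$ and $\Delta$ act on $x$ only, and we set
\[
L=\Delta-\partial_s,\qquad
\Gamma(x,s)=\begin{cases}(4\pi s)^{-n/2}e^{-|x|^2/4s}&\text{if }s>0,\\ 0&\text{if }s\le0.\end{cases}
\]

Consider an open set $\Omega\subset\R^{n+1}$, a point $X_0=(x_0,s_0)\in\Omega$, and a Brownian motion $W$ in $\R^n$ with generator $\Delta$ and $W_0=0$. The \textbf{caloric measure} $\omega_\Omega^{X_0}$ is the distribution of the point at which the path
\[
\theta\mapsto (x_0+W_\theta,\,s_0-\theta)
\]
first leaves $\Omega$. Paths which never leave $\Omega$ are discarded. This is the measure which represents the solution of the Dirichlet problem for $Lu=0$ in $\Omega$ (see \cite{Doob}). The boundary of $\Omega$ may have positive Lebesgue measure, and we ask how much of it the caloric measure can occupy.

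\subsection{Dimensions and Bourgain's constants}

\begin{definition}
(a) The \textbf{dimension} $\dim\nu$ of a finite measure $\nu$ is the infimum of the Hausdorff dimensions of the Borel sets which carry $\nu$.

(b) The \textbf{lower local dimension} of $\nu$ at $X$ is
\[
d_\nu(X)=\liminf_{\rho\to0}\frac{\log\nu(B(X,\rho))}{\log\rho}.
\]

(c) \textbf{Bourgain's constant for caloric measure} is the largest number $\beta_n$ such that $\dim\omega_\Omega^{X_0}\le n+2-\beta_n$ for all $\Omega$ and $X_0$. Likewise, $b_n$ is the largest number such that every harmonic measure in $\R^n$ has Euclidean dimension at most $n-b_n$.
\end{definition}

\begin{remark}\label{R:dim}
We will use two standard facts about a finite measure $\nu$ and a number $\alpha>0$.

$(i)$ The set $\{d_\nu\le\alpha\}$ has Hausdorff dimension at most $\alpha$. Indeed, if $\alpha'>\alpha$, each of its points is the center of arbitrarily small balls with $\nu(B(X,\rho))\ge\rho^{\alpha'}$, and the $5r$-covering lemma applies.

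$(ii)$ The set $\{d_\nu>\alpha\}$ is contained in the union over $j\in\mathbf N$ of the closed sets
\[
F_{\alpha,j}=\{X:\nu(B(X,\rho))\le j\rho^\alpha\text{ for all }\rho>0\}.
\]
\end{remark}

\subsection{Examples}
We review what is known about these constants, and then the method that we will use.

\begin{example}[Flat boundaries]\label{E:flat}
If $\Omega=\{s>0\}$, the caloric measure is a Gaussian measure on the slice $\{s=0\}$ and has dimension $n$. If $\Omega=\{x_1>0\}$, it has dimension $n+1$. In the first case the Green function jumps across the set which carries the measure, instead of vanishing there.
\end{example}

\begin{example}[Harmonic measure]
Jones and Wolff \cite{JW} proved that $b_2=1$. For $n\ge3$, Bourgain \cite{Bourgain} proved that $b_n>0$, and the examples of Wolff \cite{Wolff} show that $b_n<1$. The problem of finding $b_n$ is discussed by Bishop in \cite{Bishop}. The first explicit lower bounds, of order $n^{-2n(n-1)}/\log n$, are due to Badger and Genschaw \cite{BG-harm}, and Albert, Badger and Genschaw \cite{ABG} obtained much better numerical values. Very recently it was shown in \cite{Gap,Drop} that $b_n$ is bounded below by an absolute constant.
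\end{example}

\begin{example}[Arbitrary space-time domains]
Badger and Genschaw \cite{BG-cal} extended Bourgain's theorem to the heat equation and compared the two constants:
\begin{equation}\label{compare}
\beta_n>0\quad(n\ge1),\qquad \beta_n\le b_n\quad(n\ge2).
\end{equation}
Their lower bound depends on $n$ and is not explicit. Because of the direction of the second inequality, lower bounds on $b_n$ give no information on $\beta_n$. To our knowledge, no numerical lower bound on $\beta_n$ was known, even for $n=1$, and it was not known whether $\beta_n$ tends to $0$ as $n\to\infty$.
\end{example}

\begin{example}[Entropy along the heat flow]\label{E:entropy}
Let $u=e^{t\Delta}\nu$, where $\nu$ is a compactly supported probability measure on $\R^n$. The entropy $\int u\log u\dd x$ is a decreasing and convex function of $t$. Its growth as $t\to0$, measured against $\log(1/t)$, reflects the codimension of $\nu$ (see \cite{GS}).

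Alazard and Bresch \cite{AB} call a functional with such convex decay a strong Lyapunov functional, and they construct several for nonlinear flows. For the Boussinesq equation, they differentiate a weighted Dirichlet integral along the flow and bound its dissipation rate from below by a quartic gradient term \cite[Section 6]{AB}. Their tool is the inequality
\begin{equation}\label{AB}
\int_{\mathbf T^n}\frac{|\nabla u|^4}{u^2}\dd x\le 9\int_{\mathbf T^n}(\Delta u)^2\dd x\qquad(u>0),
\end{equation}
together with its weighted variants \cite[Propositions 2.8 and 5.4]{AB}. These extend one-dimensional inequalities of Bernis \cite{Bernis}, with constants independent of $n$. We will use a quartic bound of this kind to obtain a dimension gap independent of $n$.
\end{example}

\subsection{Main results and plan of the paper}
The following table places our result among the earlier ones.

\begin{center}
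\begin{tabular}{@{}lll@{}}
\toprule
Measure & Bound & See\\
\midrule
\textbf{Harmonic} & $b_2=1$ & \cite{JW}\\
 & $0<b_n<1$ for $n\ge3$ & \cite{Bourgain,Wolff}\\
 & explicit bounds depending on $n$ & \cite{BG-harm,ABG}\\
 & $\inf_n b_n>0$ & \cite{Gap,Drop}\\
\midrule
\textbf{Caloric} & $\beta_n>0$, not explicit & \cite{BG-cal}\\
 & $\beta_n\ge1/50$ for all $n\ge1$ (new) & Theorem \ref{T:caloric}\\
\bottomrule
\end{tabular}
\end{center}

Section \ref{S:statements} contains the precise statements and the proof of the Bernis type inequality. In Section \ref{S:identities} we compute the other dissipation rates, and in Section \ref{S:entropy} we combine them into an entropy inequality. Section \ref{S:dimension} deduces the dimension bounds. An elementary inequality is checked in Appendix \ref{A:elementary}.

\section{Statements of the main results}\label{S:statements}

\subsection{A uniform dimension bound}

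\begin{theorem}\label{T:caloric}
For every $n\ge1$, every open set $\Omega\subset\R^{n+1}$ and every $X_0\in\Omega$,
\[
\dim\omega_\Omega^{X_0}\le n+2-\frac1{50}.
\]
\end{theorem}

\begin{remark}
$(i)$ The domain may depend on time in an arbitrary way, and no capacity density condition is imposed.

$(ii)$ By \eqref{compare}, the theorem gives $b_n\ge1/50$ for all $n\ge2$. In particular it gives another proof that $\inf_nb_n>0$, a result due to \cite{Gap,Drop}.

$(iii)$ The constant $1/50$ is not optimal. It was chosen so that all computations can be checked by hand. We do not determine the value of $\beta_n$.
\end{remark}

Theorem \ref{T:caloric} will follow from a statement about heat potentials. We say that a non-zero finite positive measure $\nu$ on $\R^{n+1}$ is \textbf{admissible} if it has compact support and
\[
U(X):=\int\Gamma(X-X')\dd\nu(X')\le1\qquad\text{for all }X\in\R^{n+1}.
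\]
The function $G=1-U$ then plays the role of the Green function.

\begin{theorem}\label{T:potential}
If $\nu$ is admissible, then $d_\nu(X)\le n+2-1/50$ for $\nu$-almost every $X$ such that $U(X)=1$.
\end{theorem}

\subsection{An entropy inequality}
The heat semigroup of Example \ref{E:entropy} does not regularize in the variable $s$. We therefore run it for a random time. For $t>0$, set
\[
P_t(x,s)=\frac{t}{s^2}e^{-t/s}\,\Gamma(x,s),\qquad Q_t(x,s)=\frac{t^2}{s^3}e^{-t/s}\,\Gamma(x,s),
\]
both extended by $0$ for $s\le0$. These are smooth probability densities on $\R^{n+1}$, concentrated at the scale $\sqrt t$. They are the kernels of orders $1$ and $2$ in the parabolic version \cite{NS,ST} of the Caffarelli--Silvestre extension \cite{CS}. For an admissible $\nu$ we define
\begin{equation}\label{fg}
f(t,\cdot)=P_t*\nu,\qquad g(t,\cdot)=Q_t*G.
\end{equation}
The orders differ so that $\partial_tg=f$, as we will see in Lemma \ref{L:extension}.

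Let $s_*$ be the minimum of $s$ on the support of $\nu$, and let $\Pi=\{s>s_*\}$. Given $\eta\in C_c^\infty(\Pi)$ with $\eta\ge0$, we consider the two functionals
\[
H=\int\eta f\log f\dd X,\qquad E=-\int\eta f\log g\dd X.
\]

\begin{theorem}\label{T:entropy}
For every $n\ge1$, every admissible $\nu$ and every such $\eta$,
\begin{equation}\label{entropy}
\liminf_{t\to0}\frac{19E-84H}{\log(1/t)}\le17.96\int\eta\dd\nu.
\end{equation}
\end{theorem}

\begin{remark}
To interpret \eqref{entropy}, suppose that $\nu$ has dimension $n+2-2\delta$ and is carried by $\{U=1\}$. One expects $f\approx t^{-\delta}$ and $g\approx t^{1-\delta}$ near typical points. The left-hand side should then be $(19-103\,\delta)\int\eta\dd\nu$, which is too large when $\delta\le1/100$. This is made rigorous in Section \ref{S:dimension}.
\end{remark}

\subsection{A Bernis type inequality}
Set $D=t\partial_t$ and
\[
\cA=tL+D^2-D,\qquad \cB=tL+D^2-2D.
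\]
If $\cM$ is either of these operators, $a>0$ and $b$ are smooth functions, $\xi=b/a$ and $\Phi$ is of class $C^2$, the chain rule gives
\begin{equation}\label{chain}
\begin{aligned}
\cM\big(a\Phi(\xi)\big)&=\big(\Phi(\xi)-\xi\Phi'(\xi)\big)\cM a+\Phi'(\xi)\cM b\\
&\quad+a\Phi''(\xi)\big(t|\nabla\xi|^2+(D\xi)^2\big).
\end{aligned}
\end{equation}
To positive functions $f,g$ with $\partial_tg=f$ we associate the scale invariant quantities
\begin{equation}\label{variables}
\begin{gathered}
z=\frac{tf}{g}=\frac{Dg}{g},\qquad w=\sqrt z,\qquad \ell=\frac{Df}{f},\qquad v=\frac{Dz}{z}=1+\ell-z,\\
p=\sqrt t\,\nabla\log f,\qquad q=\sqrt t\,\nabla\log g,\qquad r=q-p=-\sqrt t\,\nabla\log z.
\end{gathered}
\end{equation}
The next proposition is the key step. It bounds from below the dissipation rate of a weighted Fisher information of $g$.

\begin{proposition}\label{P:Bernis}
Let $f,g$ be smooth positive functions on an open subset of $(0,\infty)\times\R^{n+1}$ such that
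\begin{equation}\label{system}
\partial_tg=f,\qquad Lg=f-Df.
\end{equation}
Then $\cA f=0$, $\cB g=0$ and
\begin{equation}\label{Bernis}
\cB\left(\frac{|\nabla g|^2}{g+3\sqrt{tfg}}\right)\ge\frac{3f\,|q|^2}{4w(1+3w)^2}\Big(|r|^2+v^2+2(1-\ell)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Differentiating the second equation of \eqref{system} in $t$ gives $Lf=-t\partial_t^2f$, that is, $\cA f=0$. Multiplying the same equation by $t$ and using $tf=Dg$ and $tDf=D^2g-Dg$ gives $\cB g=0$. Since $D\cB=\cB D+tL$, we also have
\[
\cB(tf)=\cB Dg=-tLg=-gz(1-\ell).
\]
Set $\Theta=g+3\sqrt{tfg}=g(1+3w)$. By \eqref{chain} with $a=g$, $b=tf$ and $\Phi(\xi)=1+3\sqrt\xi$,
\[
\cB\Theta=-\frac34\,gw\Big(|r|^2+v^2+2(1-\ell)\Big).
\]
Now apply \eqref{chain} with $a=\Theta$, $b=\partial_{x_i}g$ and $\Phi(\xi)=\xi^2$. Here $\cB b=0$ and the last term is non-negative. Summing over $i$, we obtain
\[
\cB\left(\frac{|\nabla g|^2}{\Theta}\right)\ge-\frac{|\nabla g|^2}{\Theta^2}\,\cB\Theta=-\frac{|q|^2}{t(1+3w)^2}\,\cB\Theta.
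\]
It remains to substitute $g/t=f/w^2$.
\end{proof}

\begin{remark}
$(i)$ To see the link with \eqref{AB}, perform the same computation for $\Delta(|\nabla u|^2/\sqrt u)$ on $\mathbf T^n$. An integration by parts and the Cauchy--Schwarz inequality give
\[
\int u^{-5/2}|\nabla u|^4\dd x\le16\int u^{-1/2}(\Delta u)^2\dd x,
\]
an inequality of the family studied in \cite[Proposition 5.4]{AB}. In \eqref{Bernis} the weight is a concave function of two unknowns, and the quartic term is $|q|^2|r|^2$. Weighted Dirichlet integrals were used as Lyapunov functionals by Laugesen \cite{Laugesen}.

$(ii)$ Here, informally, is how \eqref{Bernis} is used. If the entropy $H$ grows slowly, then $p$ and $\ell$ are small, and $z$ is close to $1$ on most of the mass of $f$. On the other hand, an exact identity forces $f|r|^2$ to have a definite amount of mass in the region where $z$ stays below $1$. Hence $f|r|^2$ must concentrate on a set of small $f$-measure, and the quartic term forbids this.
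\end{remark}

\section{Identities for the dissipation rates}\label{S:identities}

In this section and the next one, $\nu$ is admissible and $f,g$ are given by \eqref{fg}. Constants denoted by $C$ or hidden in $O(\cdot)$ may depend on $n$, $\nu$ and the cut-off functions, but not on $t$. They disappear in the limit $t\to0$.

\subsection{Properties of the extension}

\begin{lemma}\label{L:extension}
\begin{enumerate}[i)]
\item The functions $f$ and $g$ are smooth on $(0,\infty)\times\R^{n+1}$ and satisfy \eqref{system}. Moreover $Lg=Q_t*\nu$.
\item On $(0,\infty)\times\Pi$ we have $f>0$, $0<g\le1$, $0<z\le2$ and $\ell\le1$.
\item For every compact set $K\subset\Pi$ and all $t\in(0,1]$,
\begin{equation}\label{apriori}
\int_K\Big(f|\log f|+f|\log g|+\frac{|\nabla g|^2}{g}\Big)\dd X\le C\big(1+\log(1/t)\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
$i)$ By the semigroup property of the heat kernel,
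\[
(Q_t*\Gamma)(x,s)=\Gamma(x,s)\int_0^s\frac{t^2}{\theta^3}e^{-t/\theta}\dd\theta=\Big(1+\frac ts\Big)e^{-t/s}\,\Gamma(x,s)
\]
for $s>0$. Call this kernel $R_t$. It is smooth on $(0,\infty)\times\R^{n+1}$ once extended by $0$, and $g=1-R_t*\nu$. Direct differentiation gives
\[
\partial_tR_t=-P_t,\qquad LR_t=-Q_t,\qquad DP_t=P_t-Q_t,
\]
and the assertion follows.

$ii)$ The kernel $P_t$ is positive on $\{s>0\}$, so $f>0$ in $\Pi$. We have $0\le G\le1$, and $G=1$ for $s\le s_*$, so $0<g\le1$. Next, $DQ_t=(2-t/s)Q_t\le2Q_t$ and $G\ge0$ imply $Dg\le2g$. Finally $f(1-\ell)=Q_t*\nu\ge0$.

$iii)$ The functions $f$ and $Lg$ are non-negative and have integral $\nu(\R^{n+1})$. Since $f\le2/t$ and $f\log f\ge-1$, the first term obeys the bound. The inequality $Dg\le2g$ gives $g(t,\cdot)\ge t^2g(1,\cdot)$. Hence $|\log g|\le C+2\log(1/t)$ on compact sets, which handles the second term. For the third one, write
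\begin{equation}\label{Fisher0}
\frac{|\nabla g|^2}{g}=L(g\log g-g)-(\log g)\,Lg,
\end{equation}
and integrate against a non-negative test function equal to $1$ on $K$. The first term on the right contributes $O(1)$, because $g\log g-g$ is bounded.
\end{proof}

\subsection{The exact identities}

\begin{proposition}\label{P:identities}
Let $\phi\in C^1(0,\infty)$ and $\Psi\in C^2(0,\infty)$, and set $\Xi(z)=z^2\Psi'(z)$. On $(0,\infty)\times\Pi$ we have
\begin{align}
\cA(f\log f)&=f\big(|p|^2+\ell^2\big),\label{id1}\\
D(f\phi)&=f\big(\phi\,\ell+z\phi'v\big),\label{id2}\\
\cA(f\Psi)-2D\Big(f\,\frac\Xi z\Big)&=f\Big(\Xi'\,\big(|r|^2+v^2-2v\big)-\Xi\Big),\label{id3}\\
\frac{|\nabla g|^2}{g}&=L(g\log g-g)-f\log g+D(f\log g)-fz,\label{id4}
\end{align}
where $\phi,\Psi,\Xi$ and their derivatives are evaluated at $z$.
\end{proposition}

\begin{proof}
Identity \eqref{id1} follows from \eqref{chain} with $a=1$, $b=f$, since $\cA f=0$. Identity \eqref{id2} is the Leibniz rule, and \eqref{id4} follows from \eqref{Fisher0} and \eqref{system}.

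To prove \eqref{id3}, note that $D(g/t)=f-g/t$. Therefore
\[
\cA(g/t)=Lg+Df-2f+\frac{2g}{t}=f\,\frac{2-z}{z}.
\]
Apply \eqref{chain} with $a=f$, $b=g/t$, $\xi=1/z$ and $\Phi(\xi)=\Psi(1/\xi)$. Since $\Phi'(\xi)=-\Xi(z)$ and $\xi^2\Phi''(\xi)=\Xi'(z)$, we get
\[
\cA(f\Psi)=f\Big(\Xi'\,\big(|r|^2+v^2\big)-\frac\Xi z(2-z)\Big).
\]
By \eqref{id2} with $\Xi/z$ in place of $\phi$, and because $\ell-v=z-1$,
\[
D\Big(f\,\frac\Xi z\Big)=f\Big(\Xi'v-\frac\Xi z(1-z)\Big).
\]
Subtracting twice the last identity from the previous one gives \eqref{id3}.
\end{proof}

\section{The entropy inequality}\label{S:entropy}

In this section we prove Theorem \ref{T:entropy}. We look for a linear combination of the dissipation rates which is bounded from below pointwise. Reducing an entropy estimate to an algebraic inequality in this way is in the spirit of J\"ungel and Matthes \cite{JM}.

\subsection{A pointwise lower bound}
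For $z>0$ and $w=\sqrt z$, define
\begin{equation}\label{choices}
\begin{gathered}
\chi(z)=\frac{(1-w)_+}{5(1+3w)},\qquad \Xi(z)=\int_0^z\chi(z')\dd z',\\
\phi(z)=-\frac23(1-w)_+^2,\qquad k(z)=\frac1{140\,w(1+3w)^2}.
\end{gathered}
\end{equation}
The functions $\Xi$ and $\phi$ are of class $C^1$ on $(0,\infty)$. We set
\[
c_0=\Xi(1)=\frac25\int_0^1\frac{y(1-y)}{1+3y}\dd y=\frac{15-16\log2}{135}.
\]
Since $\log2<0.6932$, we have
\begin{equation}\label{c0}
105\,c_0>3.04.
\end{equation}

\begin{lemma}\label{L:elementary}
Let $z>0$, $\ell\le1$, $q,r\in\R^n$ and $v=1+\ell-z$. Then
\begin{equation}\label{elementary}
\begin{aligned}
|q-r|^2+\ell^2&+k|q|^2\big(|r|^2+v^2+2(1-\ell)\big)\\
&-\chi\,\big(|r|^2+v^2-2v\big)+\Xi+\phi\,\ell+z\phi'v\ \ge\ c_0.
\end{aligned}
\end{equation}
\end{lemma}

The proof is given in Appendix \ref{A:elementary}.

Let $\Psi$ be a primitive of $\Xi(z)/z^2$, and let $\Lambda=2\Xi/z+\phi$. As $z\to0$ we have $\Xi(z)=z/5+O(z^{3/2})$. Consequently
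\begin{equation}\label{bounded}
\Lambda\quad\text{and}\quad\Psi-\tfrac15\log z\quad\text{are bounded on }(0,2].
\end{equation}
Evaluate \eqref{elementary} at the quantities \eqref{variables} and multiply by $f$. The term containing $k$ is $1/105$ times the right-hand side of \eqref{Bernis}. The other terms are given by \eqref{id1}, \eqref{id2} and \eqref{id3}. With $\Theta=g+3\sqrt{tfg}$, we obtain
\begin{equation}\label{pointwise}
c_0f\le\cA\big(f\log f-f\Psi\big)+\frac1{105}\,\cB\Big(\frac{|\nabla g|^2}{\Theta}\Big)+D(f\Lambda)\qquad\text{on }(0,\infty)\times\Pi.
\end{equation}

\subsection{Proof of Theorem \ref{T:entropy}}
We use the variable $\sigma=\log(1/t)\ge0$. In this proof primes denote derivatives in $\sigma$, so that $D=-\partial_\sigma$. Introduce
\begin{gather*}
M=\int\eta f\dd X,\qquad N=\int\eta\,(f\log f-f\Psi)\dd X,\\
J=\int\eta\,\frac{|\nabla g|^2}{\Theta}\dd X,\qquad S=\int\eta f\Lambda\dd X.
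\end{gather*}
The kernels $P_t$ form an approximate identity, so $M\to m:=\int\eta\dd\nu$ as $\sigma\to\infty$. By \eqref{apriori} and \eqref{bounded}, $S$ is bounded, while $H$, $E$, $N$ and $J$ are $O(1+\sigma)$. Since $\log z=\log f-\log g-\sigma$, we have
\begin{equation}\label{N}
N=\frac45H-\frac15E+\frac\sigma5M+O(1).
\end{equation}
Since $\Theta\ge g$ and $fz\ge0$, identity \eqref{id4} gives
\begin{equation}\label{J}
J\le E+E'+C.
\end{equation}
Now integrate \eqref{pointwise} against $\eta$. In the terms containing $tL$ we move $L$ onto $\eta$ and use \eqref{apriori} and \eqref{bounded}. The result is
\begin{equation}\label{ODI}
c_0M\le N''+N'+\frac1{105}(J''+2J')-S'+C(1+\sigma)e^{-\sigma}.
\end{equation}

We average this inequality over many scales. For $T\ge1$, set
\[
\varphi_T(\sigma)=\frac4T\Big(1-\frac\sigma T\Big)_+^3,\qquad [Y]_T=-\int_0^\infty\varphi_T'\,Y\dd\sigma.
\]
The function $\varphi_T$ is of class $C^2$, is non-increasing, and has integral $1$ on $[0,\infty)$. Thus $[\,\cdot\,]_T$ is a positive linear functional, with $[\sigma]_T=1$ and $[1]_T=4/T$. If $Y=O(1+\sigma)$ is sufficiently differentiable on $[0,\infty)$, integration by parts gives
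\begin{gather*}
\int_0^\infty\varphi_TY'\dd\sigma=[Y]_T+O(1/T),\\
[Y']_T=O(1/T),\qquad\int_0^\infty\varphi_TY''\dd\sigma=O(1/T).
\end{gather*}
Indeed, the boundary terms at $\sigma=0$ are $O(1/T)$, and $|\varphi_T''|\le24/T^3$ on its support $[0,T]$.

Multiply \eqref{ODI} by $\varphi_T$ and integrate. Using \eqref{J} and then \eqref{N}, we find, as $T\to\infty$,
\begin{align*}
c_0m&\le[N]_T+\frac2{105}[J]_T+o(1)\le\Big[N+\frac2{105}E\Big]_T+o(1)\\
&=\frac1{105}\big[84H-19E\big]_T+\frac m5+o(1).
\end{align*}
By \eqref{c0}, it follows that
\[
\limsup_{T\to\infty}\,[19E-84H]_T\le(21-105c_0)\,m\le17.96\,m.
\]
If a real number $a$ is smaller than the left-hand side of \eqref{entropy}, then $19E-84H\ge a\sigma-C$ for all $\sigma\ge0$. Hence $[19E-84H]_T\ge a-4C/T$, and so $a\le17.96\,m$. This proves Theorem \ref{T:entropy}.

\section{From entropy to dimension}\label{S:dimension}

\subsection{Growth near a point where the potential is maximal}

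\begin{lemma}\label{L:growth}
Let $\nu$ be admissible, $0<\delta<1$ and $0<\gamma<1-\delta$. Assume that
\[
U(X)=1\quad\text{and}\quad\nu(B(X,\rho))\le j\rho^{\,n+2-2\delta}\quad\text{for all }\rho>0.
\]
Then there is $C=C(n,j,\delta,\gamma)$ such that, for all $t>0$ and $Y\in\R^{n+1}$,
\begin{align}
f(t,X+Y)&\le Ct^{-\delta}\big(1+\|Y\|/\sqrt t\big)^{n+2},\label{growthf}\\
g(t,X+Y)&\le Ct^{\gamma}\big(1+\|Y\|/\sqrt t\big)^{2}.\label{growthg}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $X=0$. The formula for $P_t$ gives $P_t(Y)\le Ct(\sqrt t+\|Y\|)^{-n-4}$. Therefore
\[
f(t,Y)\le Ct\sum_{i\ge0}(2^i\sqrt t)^{-n-4}\,\nu\big(B(0,2^i\sqrt t+\|Y\|)\big),
\]
which implies \eqref{growthf}.

For \eqref{growthg}, we first estimate $G$. Given $\lambda>0$ and $Y=(y,s)$ with $s>-\lambda$, set
\[
h(Y)=\int_{\R^n}\Gamma(y-x,s+\lambda)\,G(x,-\lambda)\dd x=1-\int_{\{s'<-\lambda\}}\Gamma(Y-X')\dd\nu(X'),
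\]
where $X'=(x',s')$. The second expression shows that $G(Y)\le h(Y)$.

On the strip $\{0<s\le\lambda\}$ we have $\int_0^\lambda P_t\dd t\ge(1-2/e)\Gamma\ge\Gamma/4$. Since $U(0)=1$, we deduce from \eqref{growthf} that
\[
h(0)=\int_{\{-\lambda\le s'<0\}}\Gamma(-X')\dd\nu(X')\le4\int_0^\lambda f(t,0)\dd t\le C\lambda^{1-\delta}.
\]
Let $\theta=\gamma/(1-\delta)\in(0,1)$ and $\eps\in(0,1/2)$. If $\|Y\|^2\le\eps\lambda$, then
\[
\frac{\Gamma(y-x,s+\lambda)}{\Gamma(x,\lambda)}\le C\exp\big(C\sqrt\eps\,|x|^2/\lambda\big),
\]
with $C$ depending only on $n$. Fix $\eps=\eps(n,\theta)$ so small that the right-hand side is bounded in $L^{1/(1-\theta)}(\Gamma(x,\lambda)\dd x)$, uniformly in $\lambda$. H\"older's inequality and the bound $G^{1/\theta}\le G$ then give
\[
G(Y)\le h(Y)\le C\,h(0)^\theta\le C\lambda^\gamma.
\]
Choosing $\lambda=\|Y\|^2/\eps$, we obtain $G(Y)\le C\|Y\|^{2\gamma}$ for all $Y$. Finally, $g=Q_t*G$ and $\int Q_t(Y)\|Y\|^{2\gamma}\dd Y=Ct^\gamma$, which proves \eqref{growthg}.
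\end{proof}

\subsection{Proof of Theorem \ref{T:potential}}
Let $\delta=1/100$, and suppose that the set $\{U=1,\ d_\nu>n+2-2\delta\}$ has positive measure. By Remark \ref{R:dim} and inner regularity, there is a compact set $F$ with $\nu(F)>0$, all of whose points satisfy the hypothesis of Lemma \ref{L:growth} with the same $j$. Since $U$ vanishes outside $\Pi$, we have $F\subset\Pi$. Take $\eta\in C_c^\infty(\Pi)$ with $0\le\eta\le1$ and $\eta=1$ on $F$.

For $Y=(y,s)$, write $Y_t=(\sqrt t\,y,ts)$. By Fubini's theorem and scaling,
\begin{align*}
H&=\iint\eta(X+Y_t)\log f(t,X+Y_t)\,P_1(Y)\dd Y\dd\nu(X),\\
E&=\iint\eta(X+Y_t)\,\big|\log g(t,X+Y_t)\big|\,P_1(Y)\dd Y\dd\nu(X).
\end{align*}
In the first integral we use \eqref{growthf} when $X\in F$, and $f\le2/t$ when $X\notin F$. Since $\int P_1(Y)\log(1+\|Y\|)\dd Y$ is finite, dominated convergence gives
\[
\limsup_{t\to0}\frac H{\log(1/t)}\le\delta\,\nu(F)+\int_{F^c}\eta\dd\nu.
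\]
In the second integral we keep only the points $X\in F$. By \eqref{growthg} and Fatou's lemma, and letting $\gamma$ increase to $1-\delta$,
\[
\liminf_{t\to0}\frac E{\log(1/t)}\ge(1-\delta)\,\nu(F).
\]
Theorem \ref{T:entropy} now implies that
\[
(19-103\,\delta)\,\nu(F)\le17.96\,\nu(F)+102\int_{F^c}\eta\dd\nu.
\]
We can choose $\eta$ so that the last integral is arbitrarily small. Since $19-103\,\delta=17.97$, this contradicts $\nu(F)>0$. Theorem \ref{T:potential} is proved.

\subsection{Proof of Theorem \ref{T:caloric}}
The reflection $s\mapsto-s$ is an isometry. We may therefore work with the path $Z_\theta=(x+W_\theta,s+\theta)$, which moves forward in time. We write $\mathbb P_X$ and $\mathbb E_X$ when it starts at $X=(x,s)$.

Let $\Sigma\subset\{s>0\}$ be compact and let $\zeta$ be the first time at which $Z$ meets $\Sigma$. Define
\begin{equation}\label{hitting}
\nu(A)=\int_{\R^n}\mathbb P_{(x,0)}\big(\zeta<\infty,\ Z_\zeta\in A\big)\dd x.
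\end{equation}
This measure is supported in $\Sigma$. It is finite, because the probability of meeting $\Sigma$ has Gaussian decay in $x$. The next lemma is a form of classical facts on equilibrium potentials (see \cite{Doob}). We include a proof because, as Example \ref{E:flat} shows, $U$ need not equal $1$ almost everywhere with respect to $\nu$.

\begin{lemma}\label{L:hitting}
The heat potential $U$ of the measure \eqref{hitting} satisfies $U\le1$ everywhere. Moreover, $U(X)=1$ for $\nu$-almost every $X$ such that $d_\nu(X)>n$.
\end{lemma}

\begin{proof}
For $s\le0$ we have $U=0$. Let $s>0$ and let $\psi\ge0$ be a Borel function on $\R^n$. By the strong Markov property,
\[
\int_{\R^n}\psi(x)U(x,s)\dd x=\int_{\R^n}\mathbb E_{(x,0)}\big[\psi(x+W_s);\ \zeta<s\big]\dd x\le\int_{\R^n}\psi\dd x.
\]
Thus $U(\cdot,s)\le1$ almost everywhere. By Fatou's lemma $U$ is lower semicontinuous, so the bound holds everywhere.

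By Remark \ref{R:dim}, it is enough to prove that $U=1$ almost everywhere with respect to the restriction $\mu$ of $\nu$ to $F_{\alpha,j}$, for $\alpha>n$. We have $\mu(B(Y,\rho))\le j(2\rho)^\alpha$ for all $Y$ and $\rho$. The kernel $\Gamma$ is continuous away from the origin, and $\Gamma(X)\le C\|X\|^{-n}$. Hence
\[
V(Y)=\int\Gamma(X-Y)\dd\mu(X)
\]
is a uniform limit of bounded continuous functions: the ball $B(Y,\rho)$ contributes at most $C\rho^{\alpha-n}$ to the integral. The function $V$ vanishes for large $s$, and it solves $\partial_sV+\Delta V=0$ outside $\Sigma$. So $V(Z_{\theta\wedge\zeta})$ is a bounded martingale, and
\[
V(x,0)=\mathbb E_{(x,0)}\big[V(Z_\zeta);\ \zeta<\infty\big].
\]
Integrating in $x$ and using Fubini's theorem, we get
\[
\mu(\Sigma)=\int V\dd\nu=\int U\dd\mu.
\]
Since $U\le1$, it follows that $U=1$ almost everywhere with respect to $\mu$.
\end{proof}

Lemma \ref{L:hitting} and Theorem \ref{T:potential} show that $d_\nu\le n+2-1/50$ holds $\nu$-almost everywhere. By Remark \ref{R:dim}, the measure \eqref{hitting} is carried by a Borel set of dimension at most $n+2-1/50$.

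Now let $\omega$ be the distribution of the first exit point from $\Omega$ of the path $Z$ started at $X_0=(x_0,s_0)\in\Omega$. It is carried by $\partial\Omega\cap\{s>s_0\}$, which is a countable union of compact sets. It suffices to treat the restriction of $\omega$ to one of these sets, say $\Sigma$. After a translation in time, $s_0<0$ and $\Sigma\subset\{s>0\}$.

If the path first leaves $\Omega$ at a point of $\Sigma$, then this is also the first point at which it meets $\Sigma$. By the Markov property at the moment when $Z$ crosses $\{s=0\}$, every Borel set $A\subset\Sigma$ satisfies
\[
\omega(A)\le\int_{\R^n}\Gamma(x-x_0,-s_0)\,\mathbb P_{(x,0)}\big(\zeta<\infty,\ Z_\zeta\in A\big)\dd x\le\frac{\nu(A)}{(4\pi|s_0|)^{n/2}}.
\]
So any set which carries $\nu$ also carries the restriction of $\omega$ to $\Sigma$. This proves Theorem \ref{T:caloric}.

\appendix

\section{An elementary inequality}\label{A:elementary}

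We prove Lemma \ref{L:elementary}. If $z\ge1$, then $\chi=\phi=\phi'=0$ and $\Xi=c_0$. The remaining terms in \eqref{elementary} are non-negative, because $\ell\le1$.

Assume from now on that $0<w<1$. Since $1-\ell=2-z-v$, we have
\[
v^2+2(1-\ell)=(v-1)^2+3-2w^2\ge3-2w^2.
\]
It is therefore enough to prove the two inequalities
\begin{align}
|q-r|^2+k|q|^2\big(|r|^2+3-2w^2\big)-\chi|r|^2&\ge-\frac{41}{36}\,w(1-w)^2,\label{part1}\\
\ell^2-\chi\,(v^2-2v)+\phi\,\ell+z\phi'v+\Xi-c_0&\ge\frac{41}{36}\,w(1-w)^2.\label{part2}
\end{align}

\subsection*{Proof of \eqref{part1}}
Set $e=\frac9{20}\chi$, so that $0<e<1$ and
\[
\frac{e^2}{k}=\frac{567}{500}\,w(1-w)^2\le\frac{41}{36}\,w(1-w)^2.
\]
We use $k|q|^2|r|^2\ge2e|q||r|-e^2/k$ and $q\cdot r\le|q||r|$. It remains to show that the quadratic form
\[
\big(1+k(3-2w^2)\big)|q|^2-2(1-e)|q||r|+(1-\chi)|r|^2
\]
is non-negative. This holds if $(1-e)^2\le(1+k(3-2w^2))(1-\chi)$, which is equivalent to
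\begin{equation}\label{discriminant}
\frac{\chi-2e}{k}+\frac{e^2}{k}\le(3-2w^2)(1-\chi).
\end{equation}
Since $\chi-2e=\chi/10$ and $567/500\le6/5$, the left-hand side is at most
\[
\frac{14}5w(1-w)(1+3w)+\frac65w(1-w)^2=\frac{80w+64w^2-144w^3}{20}.
\]
By convexity, $(1+3w)^{-1}\le1-\frac34w$ on $[0,1]$. So the right-hand side of \eqref{discriminant} is at least
\[
3-2w^2-3\chi\ge3-2w^2-\frac35(1-w)\Big(1-\frac34w\Big)=\frac{48+21w-49w^2}{20}.
\]
The difference of the two numerators is
\[
48-59w-113w^2+144w^3=9w(4w-3)^2+\big(103w^2-140w+48\big).
\]
The last trinomial has discriminant $19600-19776<0$. This proves \eqref{discriminant}, and hence \eqref{part1}.

\subsection*{Proof of \eqref{part2}}
Since $12y\le(1+3y)^2$, we have
\[
c_0-\Xi(z)=\frac25\int_w^1\frac{y(1-y)}{1+3y}\dd y\le\frac1{30}\int_w^1(1-y)(1+3y)\dd y=\frac{(1-w)^2(1+w)}{30}.
\]
Next, $\ell=v-(1-w^2)$ and $z\phi'=\frac23w(1-w)$. Expanding, we find
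\begin{multline*}
\ell^2-\chi\,(v^2-2v)+\phi\,\ell+z\phi'v\\
=\frac{4(1+4w)}{5(1+3w)}\,v^2-2(1-w)\frac{17+65w+15w^2}{15(1+3w)}\,v+(1-w)^2\,\frac{5+6w+w^2}3.
\end{multline*}
The minimum of this expression over $v\in\R$ is
\[
(1-w)^2\left(\frac{5+6w+w^2}3-\frac{(17+65w+15w^2)^2}{180(1+3w)(1+4w)}\right).
\]
Moreover,
\[
\frac{5+6w+w^2}3-\frac{1+w}{30}-\frac{41}{36}w=\frac{294+149w+60w^2}{180}.
\]
Thus \eqref{part2} follows if the polynomial
\begin{multline*}
(294+149w+60w^2)(1+3w)(1+4w)-(17+65w+15w^2)^2\\
=5-3w-104w^2+258w^3+495w^4
\end{multline*}
is non-negative. We write it as
\[
w\big(258w^2-104w+11\big)+\big(5-14w+495w^4\big).
\]
The trinomial has discriminant $10816-11352<0$. The second bracket is positive, since $14w<5$ when $w\le1/3$ and $495w^3>14$ when $w\ge1/3$. This completes the proof of Lemma \ref{L:elementary}.

\begin{thebibliography}{99}

\bibitem{AB}
T.~Alazard and D.~Bresch, \emph{Functional inequalities and strong Lyapunov functionals for free surface flows in fluid dynamics}, arXiv preprint, April 2020.

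\bibitem{ABG}
M.~Albert, M.~Badger and A.~Genschaw, \emph{One-ring Bourgain alternative and a 5-decimal bound on the dimension of harmonic measure}, arXiv:2610.28037 (2026).

\bibitem{BG-cal}
M.~Badger and A.~Genschaw, \emph{Hausdorff dimension of caloric measure}, arXiv:2108.12340 (2021).

\bibitem{BG-harm}
M.~Badger and A.~Genschaw, \emph{Lower bounds on Bourgain's constant for harmonic measure}, Canad. J. Math. 76 (2024), 1967--1986.

\bibitem{Bernis}
F.~Bernis, \emph{Integral inequalities with applications to nonlinear degenerate parabolic equations}, in Nonlinear problems in applied mathematics, SIAM, 1996, 57--65.

\bibitem{Bishop}
C.~J. Bishop, \emph{Some questions concerning harmonic measure}, in Partial differential equations with minimal smoothness and applications, IMA Vol. Math. Appl. 42, Springer, 1992, 89--97.

\bibitem{Bourgain}
J.~Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987), 477--483.

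\bibitem{CS}
L.~Caffarelli and L.~Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007), 1245--1260.

\bibitem{Doob}
J.~L. Doob, \emph{Classical potential theory and its probabilistic counterpart}, Springer, 1984.

\bibitem{GS}
A.~Guionnet and D.~Shlyakhtenko, \emph{On classical analogues of free entropy dimension}, J. Funct. Anal. 251 (2007), 738--771.

\bibitem{JW}
P.~W. Jones and T.~H. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. 161 (1988), 131--144.

\bibitem{JM}
A.~J\"ungel and D.~Matthes, \emph{An algorithmic construction of entropies in higher-order nonlinear PDEs}, Nonlinearity 19 (2006), 633--659.

\bibitem{Laugesen}
R.~S. Laugesen, \emph{New dissipated energies for the thin fluid film equation}, Commun. Pure Appl. Anal. 4 (2005), 613--634.

\bibitem{NS}
K.~Nystr\"om and O.~Sande, \emph{Extension properties and boundary estimates for a fractional heat operator}, Nonlinear Anal. 140 (2016), 29--37.

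\bibitem{ST}
P.~R. Stinga and J.~L. Torrea, \emph{Regularity theory and extension problem for fractional nonlocal parabolic equations and the master equation}, SIAM J. Math. Anal. 49 (2017), 3893--3924.

\bibitem{Wolff}
T.~H. Wolff, \emph{Counterexamples with harmonic gradients in $\R^3$}, in Essays on Fourier analysis in honor of Elias M. Stein, Princeton Univ. Press, 1995, 321--384.

\bibitem{Gap}
\emph{A dimension-independent gap for harmonic measure}, preprint, arXiv:2612.11001 (2026).

\bibitem{Drop}
\emph{Universal dimension drop for harmonic measure}, preprint, arXiv:2612.15393 (2026).

\end{thebibliography}

\end{document}
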